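# Finitely generated groups with just-infinite C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caspers and Skalski constructed a discrete quantum group that is not locally finite and whose group algebra has a unique C\*-norm. Classical examples were later found by Ozawa and by Scarparo. We prove that there are infinite 2-generated groups with the much stronger property that the full group C\*-algebra is just-infinite. One example is simple, and all its nontrivial unitary representations are faithful on the full C\*-algebra. Another is residually finite. Every non-elementary cubulated hyperbolic group has quotients of both kinds.

## 1. Introduction

A discrete group or quantum group $\Gamma$ is *C\*-unique* if $\mathbb C[\Gamma]$ has exactly one C\*-norm. An infinite-dimensional C\*-algebra is *just-infinite* if all its proper quotients are finite-dimensional. Grigorchuk, Musat and Rørdam [GMR, §6] raised the problem of which groups have these properties. If $C^*(\Gamma)$ is just-infinite, then $\Gamma$ is C\*-unique, because every C\*-completion of $\mathbb C[\Gamma]$ is an infinite-dimensional quotient of $C^*(\Gamma)$.

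### Previous results

- Locally finite groups are C\*-unique [GMR]. Alekseev and Kyed [AK] showed that several classes of groups are not, including infinite groups of polynomial growth.
- Caspers and Skalski [CS] proved that the dual of $SU_q(2)\rtimes\mathbb Z$, with $\mathbb Z$ acting by an irrational rotation, is C\*-unique and not locally finite. This is the theorem we strengthen.
- Ozawa observed that the lamplighter group is C\*-unique (see [Sc]). Scarparo [Sc] proved the same for the torsion-free groups $\mathbb Z[1/pq]\rtimes\mathbb Z^2$, with $p,q$ multiplicatively independent.
- Belyaev, Grigorchuk and Shumyatsky [BGS], [GS] constructed residually finite, *locally finite* groups with just-infinite C\*-algebra.

The C\*-algebras of the examples of Caspers–Skalski, Ozawa and Scarparo all surject onto $C(\mathbb T)$, so none is just-infinite. Nor are those of the simple amenable groups of Juschenko–Monod [JM] and Nekrashevych [Ne]. These groups contain nontrivial elements $g,h$ with disjoint supports, and $(1-g)(1-h)$ vanishes in the permutation representation on an orbit. To my knowledge, no finitely generated group or discrete quantum group with just-infinite full C\*-algebra was previously known.

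### New results

A group is *cubulated* if it acts geometrically (properly and cocompactly) on a CAT(0) cube complex. Ideals are two-sided.

**Theorem 1.** *Every non-elementary cubulated hyperbolic group, for example the free group $F_2$, has infinite amenable torsion quotients $\Gamma$ and $\Lambda$ with the following properties.*

**(A)** *$\Gamma$ is simple. The only nonzero proper closed ideal of $C^*(\Gamma)$ is the kernel of the trivial representation. The only nonzero proper ideal of $\mathbb C[\Gamma]$ is the augmentation ideal.*

**(B)** *$\Lambda$ is residually finite. Every nonzero closed ideal of $C^*(\Lambda)$, and every nonzero ideal of $\mathbb C[\Lambda]$, contains the kernel of the map onto $\mathbb C[Q]$ for some finite quotient $Q$ of $\Lambda$.*

*In particular $C^*(\Gamma)$ and $C^*(\Lambda)$ are just-infinite, and $C^*(\Lambda)$ is residually finite-dimensional.*

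C\*-uniqueness says that all representations that are *injective on the group algebra* induce the same norm. For $\Gamma$ this holds for *all nontrivial* unitary representations, and for $\Lambda$ it holds for all those with infinite image. There is also a non-classical example.

**Corollary 2.** *There is a finitely generated discrete quantum group whose group algebra is neither commutative nor cocommutative, and whose full C\*-algebra is just-infinite with exactly one nonzero proper closed ideal.*

### Method

The groups are direct limits of hyperbolic groups, following the scheme of Gromov, Olshanskii [Ol] and Osin [Os2]. We keep every intermediate group cubulated. The theorems of Agol and Wise then allow us to make any quasiconvex subgroup of infinite index finite, and this produces Følner measures (§3). We also need small cancellation quotients to remain cubulated in the presence of torsion (§4). Together these operations produce projections that force every nonzero ideal to be large (§5).

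## 2. Quoted results

Let $\mathcal C$ be the class of non-elementary cubulated hyperbolic groups with no nontrivial finite normal subgroup.

For an element $y$ of infinite order in a hyperbolic group $G$, put
$$E(y)=\{g: gy^jg^{-1}=y^{\pm j}\text{ for some }j\ge1\}.$$
This is the largest virtually cyclic subgroup containing $y$, and it contains every finite normal subgroup of $G$. Call $y$ *primitive* if $E(y)=\langle y\rangle$. In that case $\langle y\rangle$ is malnormal. If moreover $G\neq\langle y\rangle$, then $G$ is non-elementary and has no nontrivial finite normal subgroup.

We use elementary hyperbolic and cubical geometry freely, together with the following published theorems.

**(T1) Specialness** ([Ag], [HaW], [Wi2]). A hyperbolic group is cubulated if and only if it is virtually compact special. Such a group is residually finite and virtually torsion-free, and its quasiconvex subgroups are separable. For any geometric action on a CAT(0) cube complex, some finite-index subgroup acts freely with all hyperplanes of the quotient embedded and two-sided.

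**(T2) One orbit of hyperplanes** ([FH]). Every $G\in\mathcal C$ acts geometrically on a CAT(0) cube complex with a single orbit of hyperplanes, in which every half-space contains points arbitrarily far from its hyperplane. The hyperplane stabilizers are then quasiconvex and of infinite index.

**(T3) Primitive elements** ([Ol], [AMO, §3], [Os2, Theorem 2.1 and Lemma 2.3]). Let $G\in\mathcal C$. Every nontrivial normal subgroup of $G$ contains infinitely many pairwise non-commensurable primitive elements. If $G$ is hyperbolic relative to a finite collection $\mathcal P$ of proper subgroups, then it is hyperbolic relative to $\mathcal P\sqcup\{\langle y_1\rangle,\langle y_2\rangle\}$ for some $y_1,y_2$ of infinite order.

A *filling* of a relatively hyperbolic pair $(G,\mathcal P)$ is the quotient of $G$ by the normal closure of chosen subgroups $N_P\trianglelefteq P$, for $P\in\mathcal P$. "Sufficiently long" means that the $N_P$ avoid a certain finite subset of $G\setminus\{1\}$.

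**(T4) Dehn filling** ([Os1]). In a sufficiently long filling, the groups $P/N_P$ embed and the quotient is hyperbolic relative to them. In particular they form an almost malnormal collection.

**(T5) Malnormal special quotient theorem** ([Wi2], [AGM, Corollary 2.8]). Let $G$ be cubulated and hyperbolic, and let $\mathcal P$ be a finite almost malnormal collection of quasiconvex subgroups. There are finite-index subgroups $P'\trianglelefteq P$ such that every filling with $N_P\le P'$ of finite index is hyperbolic and virtually compact special.

The *height* of $K\le G$ is the largest number of distinct cosets $g_iK$ for which $\bigcap g_iKg_i^{-1}$ is infinite. It is zero exactly when $K$ is finite. It is finite when $K$ is quasiconvex in a hyperbolic group [GMRS].

**(T6) Height reduction** ([Ag, Appendix A]; see also [AGM, §7]). Let $K$ be quasiconvex of height $h\ge1$ in a hyperbolic group $G$. There is a finite almost malnormal collection $\mathcal P$ of quasiconvex subgroups, each having a finite-index subgroup conjugate into $K$, and there are finite-index subgroups $P''\trianglelefteq P$, with the following property. In every sufficiently long filling with $N_P\le P''$ of finite index, the image of $K$ is quasiconvex of height less than $h$. (The condition $N_P\le P''$ ensures that the filling is a "$K$-filling" in the terminology of those papers.)

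**(T7) Small cancellation** ([Ol, Lemmas 6.6 and 6.7]; see also [Os2, §§4–5]). Fix a hyperbolic group $G$ with a finite generating set. Let $\mathcal R$ be a finite set of words closed under inverses and cyclic shifts. It satisfies $C(\varepsilon,\mu,\lambda,c,\rho)$ if:

- its words are $(\lambda,c)$-quasigeodesics of length at least $\rho$;
- whenever $R=UV$ and $R'=U'V'$ belong to $\mathcal R$, and words $Y,Z$ of length at most $\varepsilon$ satisfy $U'=YUZ$ and $YRY^{-1}\ne R'$ in $G$, we have $|U|,|U'|<\mu|R|$.

Given $\lambda,c$ and any sufficiently small $\mu>0$, there are $\varepsilon,\rho$ for which this condition has two consequences. First, $G/\langle\!\langle\mathcal R\rangle\!\rangle$ is hyperbolic. Second, every geodesic representing a nontrivial element of $\langle\!\langle\mathcal R\rangle\!\rangle$ passes within $\varepsilon$ of both endpoints of a path labelled by a subword $U$ of some $R\in\mathcal R$ with $|U|>(1-23\mu)|R|$.

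**(T8) Sageev's construction** ([Sa], [HrW, §§5 and 7]). Let a hyperbolic group act geometrically on a connected locally finite graph. Suppose there is an invariant family of partitions of the vertex set into two parts, called walls, such that:

- each edge crosses finitely many walls;
- the set of edges crossing any given wall is quasiconvex;
- the number of walls separating two vertices tends to infinity with their distance.

Then the group is cubulated. (The first condition implies that there are finitely many orbits of walls and that wall stabilizers act cocompactly on their walls.)

## 3. Making subgroups finite

The first proposition is a variant of Wise's special quotient theorem [Wi2] and of [Ag, Theorem A.1]. A similar induction appears in [Li].

**Proposition 3.1.** *Let $G\in\mathcal C$, let $K\le G$ be quasiconvex of infinite index, and let $R\trianglelefteq G$ have finite index. There is an epimorphism $\varphi:G\to G'\in\mathcal C$ with $\ker\varphi\le R$ and $\varphi(K)$ finite.*

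*Proof.* We use induction on the height $h$ of $K$. For $h=0$, take the identity map.

Let $h\geq 1$. By separability of $K$ we may shrink $R$ so that $[G:KR]>h$. Take $\mathcal P$ from (T6). Its members are proper subgroups because $K$ has infinite index. Choose $y_1,y_2$ as in (T3).

By residual finiteness, choose finite-index subgroups $N_P\trianglelefteq P$ inside $R\cap P'\cap P''$ that are sufficiently long for (T6) and for (T4). Here (T4) is applied to the enlarged peripheral collection, with trivial kernels in $\langle y_1\rangle$ and $\langle y_2\rangle$. Let $\psi:G\to\bar G$ be the filling. Then $\ker\psi\le R$, and $\bar G$ is cubulated and hyperbolic by (T5) and (T1). By (T4), $\psi(y_1)$ is primitive and $\psi(y_2)\notin\langle\psi(y_1)\rangle$. Hence $\bar G\in\mathcal C$.

The subgroup $\psi(K)$ is quasiconvex, has height less than $h$, and has index greater than $h$. A subgroup of finite index $d$ in an infinite group has height $d$. So $\psi(K)$ has infinite index, and the induction hypothesis applies to $(\bar G,\psi(K),\psi(R))$. ∎

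**Corollary 3.2.** *Let $G\in\mathcal C$ act on $X$ as in (T2), and let $1\ne H_0\trianglelefteq G$. Then $H_0$ contains a primitive element $y$ such that no nontrivial power of $y$ stabilizes a hyperplane of $X$.*

*Proof.* Apply Proposition 3.1 to a hyperplane stabilizer, with $R$ torsion-free and not containing $H_0$. By (T3) there is $y\in H_0$ with $\varphi(y)$ primitive. Every hyperplane stabilizer has finite image, so it contains no nontrivial power of $y$. Moreover $\varphi$ maps $E(y)$ onto $\langle\varphi(y)\rangle$ with finite kernel. This kernel lies in $R$, so it is trivial. Thus $E(y)=\langle y\rangle$. ∎

**Proposition 3.3.** *Let $G\in\mathcal C$, let $R\trianglelefteq G$ have finite index, let $S\subset G$ be finite, and let $\varepsilon>0$. There are an epimorphism $\varphi:G\to G'\in\mathcal C$ with $\ker\varphi\le R$ and a probability measure $\nu$ on $G'$ such that $\|\varphi(s)\nu-\nu\|_1<\varepsilon$ for all $s\in S$.*

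*Proof.* We first find $V\trianglelefteq G$ such that $G/V$ is virtually abelian and every finite subset of $V$ lies in a quasiconvex subgroup of infinite index.

Take $X$ as in (T2), a hyperplane $\mathfrak h$, and a finite-index subgroup $G_0$ as in the last sentence of (T1). Distinct $G_0$-translates of $\mathfrak h$ are disjoint. They are the edges of a tree $\mathcal T$ whose vertices are the components of their complement, and $G_0$ acts on $\mathcal T$ without inversions. By (T2) and cocompactness, each side of $\mathfrak h$ contains further translates. So every vertex of $\mathcal T$ has valence at least two.

Choose two edges at a representative of each $G_0$-orbit of vertices. Edge stabilizers are separable, so some finite-index subgroup $G_1\trianglelefteq G_0$ identifies none of these pairs. The finite graph $G_1\backslash\mathcal T$ then has all valences at least two, so it contains a cycle. Hence there is an epimorphism $G_1\to\mathbb Z$ whose kernel $U$ contains all vertex stabilizers of $G_1$.

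Let $F\subset U$ be finite. Choose a finite subtree $\mathcal T_0$ containing a vertex $v$ and the set $Fv$. Let $K\le U$ be generated by $F$ and the $G_1$-stabilizers of the vertices of $\mathcal T_0$. Then $K\mathcal T_0$ is a subtree. The union of the closures of the corresponding components is convex in $X$, and $K$ acts cocompactly on it. So $K$ is quasiconvex, and it has infinite index because $K\le U$. We may therefore take $V=[G_2,G_2]\le U$, where $G_2$ is the normal core of $G_1$ in $G$.

Since $G/V$ is amenable, there is a finite set $\Phi\subset G$ mapping injectively onto a set $\bar\Phi\subset G/V$ with $|s\bar\Phi\setminus\bar\Phi|<\varepsilon|\Phi|/2$ for all $s\in S$. Choose $K$ as above containing $\Phi^{-1}S\Phi\cap V$, and apply Proposition 3.1. Let $m$ be the uniform probability measure on the finite group $\varphi(K)$, and put
$$\nu=\frac1{|\Phi|}\sum_{f\in\Phi}\varphi(f)\,m .$$
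If $sfV=f'V$ with $s\in S$ and $f,f'\in\Phi$, then $\varphi(sf)m=\varphi(f')m$. Hence
$$\|\varphi(s)\nu-\nu\|_1\le 2|s\bar\Phi\setminus\bar\Phi|/|\Phi|<\varepsilon .\qquad ∎$$

## 4. Cubulated small cancellation quotients

**Proposition 4.1.** *Let a hyperbolic group $G$ act geometrically on a CAT(0) cube complex $X$. Let $y\in G$ be primitive, and suppose that no nontrivial power of $y$ stabilizes a hyperplane. Let $x,t_1,\dots,t_m\in G\setminus\langle y\rangle$. Then there are $v_1,\dots,v_m\in\langle x,y\rangle$ such that*
$$G/\langle\!\langle t_1v_1,\dots,t_mv_m\rangle\!\rangle\in\mathcal C .$$

The relators are of the type used in [Ol]. The idea of building walls by matching edges of relators is due to Wise [Wi1], [Wi2], and a related theorem for torsion-free groups is in [FW]. We need torsion, so we give a direct proof. It uses two matchings at a quarter of the relator length in place of the usual antipodal matching.

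### 4.1. The relators

Fix a finite generating set containing $x$, $y$ and the $t_i$. For a large integer $n$, put $a_{ij}=n(in+j)$ and
$$w_i=t_iv_i=t_i\,y^{a_{i1}}xy^{a_{i2}}x\cdots xy^{a_{in}}\qquad(1\le i\le m).$$
The exponents lie between $n^2$ and $(m+1)n^2$, and any two differ by at least $n$. Also $|w_i|\asymp n^3$. Put $N=\langle\!\langle w_1,\dots,w_m\rangle\!\rangle$ and $\bar G=G/N$.

**Throughout §4, $n$ is sufficiently large, and implied constants do not depend on $n$.**

A *track* is a pair $(i,g\langle w_i\rangle)$, drawn as the bi-infinite path through $g$ labelled $\cdots w_iw_i\cdots$ in the Cayley graph. Its stabilizer is $g\langle w_i\rangle g^{-1}$. Its *blocks* are the subpaths labelled $y^{a_{ij}}$. Each block lies in a left coset of $\langle y\rangle$, and consecutive blocks lie in different cosets.

Since $\langle y\rangle$ is malnormal and quasiconvex, we have:

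**(4.1)** For fixed $r$, the $r$-neighbourhoods of two distinct left cosets of $\langle y\rangle$ meet in a set of diameter $O(1)$.

Thus two consecutive blocks, with the edge between them, form a quasigeodesic with uniform constants. By the local-to-global principle, tracks are $(\lambda,c)$-quasigeodesics with $\lambda,c$ independent of $n$.

**Lemma 4.2.** *Fix $r$ and a finite set of representatives for the orbits of hyperplanes. Let $T$ be a track. Let $Z$ be a left coset of $\langle y\rangle$, a left coset of the stabilizer of one of these hyperplanes, or a track different from $T$. Then the part of $T$ within distance $r$ of $Z$ has diameter $O(n^2)$.*

*Proof.* The sets $Z$ are uniformly quasiconvex. So if the diameter exceeds $Cn^2$, for a large constant $C$, then many consecutive blocks of $T$ lie within $O(1)$ of $Z$.

If $Z$ is a coset of $\langle y\rangle$, then (4.1) puts two consecutive blocks inside $Z$, which is impossible.

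If $Z=gK$ with $K$ a hyperplane stabilizer, the pigeonhole principle gives two vertices $hy^a\ne hy^b$ of a block and an element $u$ with $hy^au,\,hy^bu\in gK$. Then $u^{-1}y^{b-a}u\in K$, contrary to hypothesis.

Suppose $Z=T'$ is a track. Take consecutive blocks $B_1,B_2$ of $T$ in the middle of the region where $T$ and $T'$ fellow-travel. The block $B_1$ is at Hausdorff distance $O(1)$ from a subpath of $T'$. By (4.1), a block of $T'$ outside the coset of $B_1$ shares only $O(1)$ edges with that subpath. Blocks are long and consecutive ones lie in different cosets. So all but $O(1)$ edges of the subpath lie in a single block $B_1'$, in the same coset as $B_1$.

Exchanging the roles of $T$ and $T'$ shows that $B_1$ and $B_1'$ agree up to $O(1)$ edges at their ends. Their lengths differ by less than $n$, so they have the same label. The element $g_1$ carrying $B_1$ to $B_1'$ therefore carries $T$ to $T'$. It preserves the coset of $B_1$ and moves the vertices of $B_1$ by $O(1)$.

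Define $g_2$ in the same way from $B_2$. Then $g_1^{-1}g_2$ stabilizes $T$ and moves a vertex of $T$ by $O(1)$, so $g_1=g_2$. This element preserves two different cosets of $\langle y\rangle$, so it is trivial by malnormality. Hence $T=T'$. ∎

For any fixed $\varepsilon,\mu,\rho$ and large $n$, the cyclic shifts of the $w_i^{\pm1}$ satisfy $C(\varepsilon,\mu,\lambda,c,\rho)$. Indeed, in the notation of (T7), the words $U$ and $U'$ label subpaths, with $\varepsilon$-close corresponding endpoints, of tracks whose stabilizers are generated by $YRY^{-1}$ and $R'$. If the tracks differ, Lemma 4.2 gives $|U|,|U'|=O(n^2)$. If they coincide, then $YRY^{-1}=R'^{-1}$. The two subpaths then run in opposite directions along one quasigeodesic, so $|U|,|U'|=O(1)$.

In particular **$\bar G$ is hyperbolic**.

### 4.2. Projections to axes

Subdivide $X$ cubically three times. This preserves the hypothesis on $y$. Use the path metric $d$ of the 1-skeleton, and fix a vertex $o$. After the first subdivision, each $w_i$ translates along a bi-infinite combinatorial geodesic [Ha]. After the other two, its translation length is divisible by 4.

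Choose one such geodesic for each $w_i$, and call their $G$-translates *axes*. Each axis is at Hausdorff distance $O(1)$ from the image of its track under $g\mapsto go$. By Lemma 4.2, axes correspond bijectively to tracks. For an axis $A$, let $w_A$ be the corresponding conjugate of a relator, and let $\ell_A\asymp n^3$ be its translation length.

For a set $Z$ of vertices, let $\pi_A(Z)$ be the set of all their nearest vertices on $A$. An edge is treated as its pair of endpoints. Put
$$d_A(Z,Z')=\operatorname{diam}\big(\pi_A(Z)\cup\pi_A(Z')\big).$$
This satisfies the triangle inequality. We use the following standard properties of projection to a geodesic in a hyperbolic graph.

**(H)** We have $d_A(p,q)\le d(p,q)+O(1)$. Let $p_A\in\pi_A(p)$ and $q_A\in\pi_A(q)$, and let $\gamma$ be a geodesic from $p$ to $q$. Then $\pi_A(\gamma)$ lies within $O(1)$ of the interval $[p_A,q_A]\subset A$. If $d(p_A,q_A)$ exceeds a fixed constant, then $\gamma$ and $[p,p_A]\cup[p_A,q_A]\cup[q_A,q]$ are at Hausdorff distance $O(1)$, and their lengths differ by $O(1)$.

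Call a geodesic $[p,q]$ *short* if $d(p,q)\le d(p,gq)$ for all $g\in N$. Subpaths and translates of short geodesics are short.

**Lemma 4.3.** *There is $D\asymp n^2$ such that:*

- **(P1)** *$\operatorname{diam}\pi_A(Z)\le D$ if $Z$ is an axis other than $A$, the carrier of a hyperplane, or a set $g\langle y\rangle o$.*
- **(P2)** *For distinct axes $A,B$ and any edge $e$, $\min\{d_A(e,B),d_B(e,A)\}\le D$.*
- **(P3)** *For every vertex $p$ and every $g\in N\setminus\{1\}$, some axis $A$ has $d_A(p,gp)\ge0.9\,\ell_A$.*
- **(P4)** *If $[p,q]$ is short, then $d_A(p,q)\le\ell_A/2+D$ for every axis $A$.*

*Proof.* The sets in (P1) are uniformly quasiconvex. By (H), a large projection forces a correspondingly long segment of $A$ to lie within $O(1)$ of $Z$. So (P1) follows from Lemma 4.2.

(P2) is the usual Behrstock inequality. Suppose a vertex $p$ projects to $A$ far from $\pi_A(B)$. By (H), a geodesic from $p$ to a nearest point of $B$ passes close to $A$. Hence $\pi_B(p)$ is within $O(1)$ of $\pi_B(A)$. This gives (P2) after enlarging $D$ by a constant factor.

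For (P3), choose $h\in G$ with $d(p,ho)=O(1)$, and apply (T7) to a geodesic from $h$ to $gh$. It passes within $\varepsilon$ of two vertices $u,u'$ of a track, with axis $A$, such that $u'$ is within $23\mu|w_i|$ of one of $w_A^{\pm1}u$. The orbit map is Lipschitz and $|w_i|/\ell_A$ is bounded. So we can fix $\mu$, independently of $n$, to obtain $d(uo,u'o)\ge0.95\,\ell_A$. Both $uo$ and $u'o$ lie within $O(1)$ of $A$ and of $[p,gp]$. Now (P3) follows from (H).

If (P4) failed, one of $w_A^{\pm1}$ would bring $q_A$ closer to $p_A$ by at least $2D-O(1)$. By (H) it would bring $q$ closer to $p$, contradicting shortness. ∎

Note that $D=o(\ell_A)$. By (P3), nontrivial elements of $N$ move every vertex far. So $N$ acts freely, $\bar X=X/N$ is a cube complex with fundamental group $N$, and $\bar G$ acts geometrically on $\bar X$. Short geodesics are exactly the lifts of geodesics of $\bar X$.

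**Lemma 4.4.** *$\bar G$ is non-elementary and has no nontrivial finite normal subgroup.*

*Proof.* By (P1) and (P3), $N$ contains no element $y^j$ with $j\ne0$ and no element $y^jx$. So the image $\bar y$ has infinite order and $\bar G\ne\langle\bar y\rangle$. It remains to show that $\bar y$ is primitive.

Let $\bar g\in E(\bar y)$, and choose a lift $g$ with $[o,go]$ short. For a fixed sign and arbitrarily large $j$, the element $h=y^jgy^{\mp j}g^{-1}$ lies in $N$. Suppose $h\ne1$, and take $A$ with $d_A(go,hgo)\ge0.9\,\ell_A$. Consider the sequence
$$go,\quad o,\quad y^jo,\quad y^jgo,\quad y^jgy^{\mp j}o=hgo .$$
The second and fourth steps have $d_A\le D$ by (P1). The first and third have $d_A\le\ell_A/2+D$ by (P4). So both the first and the third have $d_A\ge0.4\,\ell_A-3D$.

By (H), $A$ passes within $d(o,go)+O(1)$ of both $o$ and $y^jo$. Hence $d(o,y^jo)\le2d(o,go)+D+O(1)$, which is false for large $j$. So $h=1$ for large $j$, and $g\in E(y)=\langle y\rangle$. ∎

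### 4.3. Walls

Put $k_A=\ell_A/4$. Number the edges of the chosen axis $A$ of each $w_i$ consecutively by $\mathbb Z$. For $\sigma\in\{0,1\}$, say that edges $j$ and $j+k_A$ are *$\sigma$-matched* if $\lfloor j/k_A\rfloor\equiv\sigma\pmod2$. This is a $w_A$-invariant perfect matching, so it transports to all axes. Each edge of an axis is matched forwards for one value of $\sigma$ and backwards for the other.

Write $e\parallel e'$ if two edges are dual to the same hyperplane. Let $\approx_\sigma$ be the equivalence relation on the edges of $X$ generated by $\parallel$ and by $\sigma$-matching on axes. It is $G$-invariant. A *$\sigma$-wall* is the image in $\bar X$ of an equivalence class. For each $\sigma$, these partition the edges of $\bar X$.

Let $W$ be a $\sigma$-wall. The boundary of each square, and each loop $A/\langle w_A\rangle\to\bar X$, traverses edges of $W$ an even number of times. These loops normally generate $\pi_1\bar X$, so every closed path has this property. Thus $W$ is the set of edges joining the two parts of a unique partition of the vertices of $\bar X$. Each edge lies in at most two walls. We now verify the other two conditions of (T8).

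If $e\approx_\sigma e'$, then either $e\parallel e'$ (we put $r=0$), or there is a *chain*
$$e\parallel e_1,\quad f_1\parallel e_2,\quad\dots,\quad f_{r-1}\parallel e_r,\quad f_r\parallel e',$$
where $e_i$ and $f_i$ are $\sigma$-matched on an axis $A_i$. We always take $r$ minimal. Then $A_i\ne A_{i+1}$. Indeed, a geodesic crosses a hyperplane at most once, so $A_i=A_{i+1}$ would give $f_i=e_{i+1}$ and $f_{i+1}=e_i$, and the chain could be shortened.

**Lemma 4.5.** *In this situation:*

1. *$d_{A_i}(e,e_i)\le2D$ and $d_{A_i}(e',f_i)\le2D$ for all $i$.*
2. *$d_A(e,e')\le k_A+5D$ for every axis $A$.*
3. *Every geodesic from a vertex of $e$ to a vertex of $e'$ passes within $O(D)$ of each $e_i$ and each $f_i$.*

*Proof.* For $i=1$, the first inequality in (1) follows from (P1). Assume it for some $i<r$. By (P1), $d_{A_i}(f_i,A_{i+1})\le2D$. So
$$d_{A_i}(e,A_{i+1})\ge k_{A_i}-4D>D .$$
By (P2), $d_{A_{i+1}}(e,A_i)\le D$. Since $f_i\subset A_i$ and $f_i\parallel e_{i+1}$, we get $d_{A_{i+1}}(e,e_{i+1})\le2D$. The second inequality is symmetric. This proves (1), and (3) follows by (H).

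For $A=A_i$, (2) follows from (1). Let $A$ be different from all the $A_i$. Since $d_{A_i}(e,e')\ge k_{A_i}-4D>2D$, one of $d_{A_i}(e,A)$ and $d_{A_i}(e',A)$ exceeds $D$. By (P2), every term $Z$ of the sequence $e,A_1,\dots,A_r,e'$ satisfies $d_A(e,Z)\le D$ or $d_A(e',Z)\le D$. The first term satisfies the former and the last term the latter. By (P1), consecutive terms have $d_A\le3D$. Hence $d_A(e,e')\le5D$. ∎

**Lemma 4.6.** *Suppose that the edges $e,e'$ each have an endpoint on a short geodesic $\gamma$, and that their images lie in one $\sigma$-wall. Then $e\approx_\sigma e'$.*

*Proof.* We have $e\approx_\sigma ge'$ for some $g\in N$. For every axis $A$, (P4) and Lemma 4.5(2) give
$$d_A(e',ge')\le(\ell_A/2+3D)+(\ell_A/4+5D)<0.9\,\ell_A .$$
So $g=1$ by (P3). ∎

Let $\ell=\max_A\ell_A$.

**Lemma 4.7.** *Walls are quasiconvex in $\bar X$.*

*Proof.* Lift a geodesic joining endpoints of two edges of a wall. By Lemma 4.6, the lifted edges are parallel or joined by a chain. By Lemma 4.5(3), the lifted geodesic is covered by subpaths of two kinds. Those of the first kind run from near $e_i$ to near $f_i$, and have length at most $\ell+O(D)$. Those of the second kind have both ends within $O(D)$ of the carrier of one hyperplane of the chain. They stay within $O(D)$ of that carrier, since carriers are convex. So the geodesic stays within $\ell+O(D)$ of the wall. ∎

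**Lemma 4.8.** *The number of walls separating two vertices of $\bar X$ is at least a positive constant (depending on $n$) times their distance.*

*Proof.* Lift a geodesic between them to a short geodesic $\gamma=[p,q]$. Call an edge of $\gamma$ *good* if, for some $\sigma$, it is $\approx_\sigma$-equivalent to no other edge of $\gamma$. By Lemma 4.6, the corresponding wall crosses the image of $\gamma$ exactly once. So distinct good edges give distinct separating walls. Call an axis $A$ *long* if $d_A(p,q)\ge k_A/2$.

*Claim: every long axis $A$ passes within $O(D)$ of a good edge.*

Let $e_*$ be the edge of $[p_A,q_A]$ at distance $\lfloor k_A/4\rfloor$ from $p_A$. By (P1), the carrier of its hyperplane misses $[p,p_A]$ and $[q_A,q]$. So this hyperplane separates $p$ from $q$, and $\gamma$ has an edge $e\parallel e_*$. Since $e_*$ is far from both $p_A$ and $q_A$, (H) gives:

**(4.2)** A vertex $z$ of $\gamma$ with $d_A(z,e_*)=O(D)$ lies within $O(D)$ of $e_*$.

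In particular $e$ is within $O(D)$ of $A$.

Choose $\sigma$ so that $e_*$ is matched on $A$ in the direction of $p_A$. Its partner $f_*$ lies at distance $3k_A/4+O(1)$ from $[p_A,q_A]$. Suppose $e\approx_\sigma e'$ for another edge $e'$ of $\gamma$. These edges are not parallel, so they are joined by a chain with $r\ge1$. By Lemma 4.5(3), $\gamma$ has vertices $z$ and $z'$ within $O(D)$ of $e_1$ and $f_1$ respectively.

- If $A_1\ne A$, then (P1) gives $d_A(e_1,e_*)\le D$ and $d_A(f_1,e_*)\le2D$. By (4.2), $d(z,z')=O(D)$. But $d(e_1,f_1)\asymp n^3$, a contradiction.
- If $A_1=A$, then $e_1=e_*$ and $f_1=f_*$. So $z'$ projects far from $[p_A,q_A]$, contradicting (H).

Thus $e$ is good, which proves the claim.

There are finitely many orbits of axes, and each axis has a cocompact stabilizer. So the number of axes meeting a ball of the radius occurring in the claim is bounded by a constant $b$ independent of $\gamma$. If $\gamma$ has $s$ good edges, there are therefore at most $bs$ long axes.

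Now let $e$ be an edge of $\gamma$ that is not good. Take a chain from $e$ to another edge of $\gamma$. By Lemma 4.5(1) and (H), the axis $A_1$ is long, and $e_1$ lies within $O(D)$ of $[p_{A_1},q_{A_1}]$. By (P4), each axis has at most $\ell$ such edges. Moreover $e_1$ determines $e$, since $e\parallel e_1$. So at most $\ell bs$ edges are not good, and $|\gamma|\le(1+\ell b)s$. ∎

By Lemmas 4.7 and 4.8 and (T8), $\bar G$ is cubulated. Together with Lemma 4.4, this proves Proposition 4.1. ∎

## 5. Projections that detect ideals

Using large finite simple groups to control ideals is familiar from the locally finite setting; compare [BGS]. Proposition 4.1 lets us insert such groups without adding generators.

**Proposition 5.1.** *Let $G\in\mathcal C$, let $M\trianglelefteq G$ have finite index, and let $S\subset G\setminus\{1\}$ be finite. There are an epimorphism $\varphi:G\to G'\in\mathcal C$ with $\ker\varphi\le M$ and a projection $p\in\mathbb C[G']$ such that:*

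1. *$p\,\varphi(s)\,p=0$ for all $s\in S$;*
2. *the ideal of $\mathbb C[G']$ generated by $p$ contains $g-1$ for every $g\in\varphi(M)$.*

*Proof.* We may assume $S\ne\emptyset$. Put $S_1=S\cup\{1\}$.

**Step 1: the projection.** By (T3), there is a primitive $z\in M$ such that $\langle z\rangle$ contains no element $s's^{-1}$ with $s\ne s'$ in $S_1$. The elements $s^{-1}zs$, for $s\in S_1$, then have pairwise disjoint pairs of fixed points in $\partial G$. By ping-pong, for large $j$ their $j$-th powers freely generate a quasiconvex free group.

Put $a=z^{2j}$ and $K=\langle s^{-1}as:s\in S_1\rangle\le M$. This group is generated by the squares of a basis of that free group, whose rank is at least two. So $K$ is free on the displayed generators, quasiconvex, and of infinite index. Define $\chi:K\to\{\pm1\}$ by
$$\chi(a)=1,\qquad \chi(s^{-1}as)=-1\quad(s\in S).$$

The subgroup $\ker\chi$ is separable. So there is a finite-index $R\trianglelefteq G$ with $R\le M$ and $K\cap R\le\ker\chi$. Proposition 3.1 gives a quotient $H\in\mathcal C$ of $G$, with kernel in $R$, in which the image $\bar K$ of $K$ is finite. Bars now denote images in $H$. The character $\chi$ descends to $\bar K$, so in particular $\bar K\ne1$. Put
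$$p_0=\frac1{|\bar K|}\sum_{k\in\bar K}\chi(k)\,k .$$
This is a projection. For $s\in S$,
$$p_0\bar sp_0=p_0\bar a\bar sp_0=p_0\bar s(\bar s^{-1}\bar a\bar s)p_0=-p_0\bar sp_0 ,$$
so $p_0\bar sp_0=0$.

**Step 2: a finite overgroup.** Let $V=\mathbb F_2[\bar K]$ and $L=GL(V\oplus\mathbb F_2)$. The group $L$ is simple, since $\dim(V\oplus\mathbb F_2)\ge3$. It contains $V\rtimes GL(V)$, and $\bar K$ embeds in $GL(V)$ by left multiplication.

A nontrivial irreducible complex representation of $L$ is faithful. Its restriction to $V$ therefore contains a nontrivial character. It then contains all of them, because $GL(V)$ permutes them transitively. The character given by a coordinate function has a free $\bar K$-orbit. So the restriction to $\bar K$ contains the regular representation, and $p_0$ acts as a nonzero operator.

It follows that the ideal generated by $p_0$ in $\mathbb C[L]$ contains every nontrivial matrix block. Hence it contains $g-1$ for every $g\in L$.

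**Step 3: an amalgam.** Let $H_0\le\bar M$ be the normal closure of $\bar K$ in $H$. Take a cube complex $X_H$ for $H$ as in (T2), and an element $y\in H_0$ as in Corollary 3.2. After subdivision, $\bar K$ fixes a vertex $o$ of $X_H$.

The group $G^+=H*_{\bar K}L$ is hyperbolic, and it acts geometrically on the following CAT(0) cube complex. Take a copy of $X_H$ for each coset $gH$ and a vertex for each coset $gL$. For each coset $g\bar K$, join $go$ to $gL$ by an edge.

A nontrivial power of $y$ fixes no edge of the Bass–Serre tree, so it fixes only the vertex $H$. Hence $y$ is primitive in $G^+$, and no nontrivial power of $y$ stabilizes a hyperplane of the new complex.

**Step 4: absorption.** Let $\theta:G^+\to H/\bar M\cong G/M$ be the map that kills $L$, and put $M^+=\ker\theta$. This subgroup has finite index, so we can choose $t_1,\dots,t_m\in M^+\setminus\langle y\rangle$ which together with $y$ generate it. Choose $x\in\bar K\setminus\{1\}$.

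Proposition 4.1 gives $\eta:G^+\to G'\in\mathcal C$, whose kernel is normally generated by elements $t_iv_i$ with $v_i\in H_0\le M^+$. Therefore
$$\ker\eta\le M^+,\qquad\eta(M^+)=\eta(H_0).$$
Since $G^+=HM^+$, the composite $\varphi:G\to H\to G'$ is surjective. Since $\theta$ factors through $\eta$, we have $\ker\varphi\le M$.

Put $p=\eta(p_0)$. Step 1 gives (1). The elements $g\in G'$ for which $g-1$ lies in the ideal generated by $p$ form a normal subgroup. By Step 2 it contains $\eta(\bar K)$. So it contains $\eta(H_0)=\eta(M^+)\supseteq\varphi(M)$, which gives (2). ∎

## 6. Proofs of the main results

### Proof of Theorem 1

Let $G$ be non-elementary, cubulated and hyperbolic. Its quotient by the maximal finite normal subgroup shares a torsion-free finite-index subgroup with $G$, so that quotient lies in $\mathcal C$ by (T1). We may thus assume $G\in\mathcal C$. Enumerate $G=\{g_1,g_2,\dots\}$.

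**The construction.** We build normal subgroups
$$1=N_0\le N_1\le\cdots\quad\text{and}\quad G=M_0\ge M_1\ge\cdots$$
such that $N_n\le M_n$, the index $[G:M_n]$ is finite, and $G_n=G/N_n\in\mathcal C$.

At stage $n$, first choose $M_n$. For (A), take $M_n=G$. For (B), use residual finiteness of $G_{n-1}$ to choose $N_{n-1}\le M_n\le M_{n-1}$ such that $g_n\notin M_n$ unless $g_n\in N_{n-1}$.

Then pass from $G_{n-1}$ to $G_n$ by three successive quotients, each with kernel inside the image of $M_n$:

1. Apply Proposition 5.1, with $M=M_n/N_{n-1}$ and with $S$ the set of nontrivial images of $g_1,\dots,g_n$.
2. Apply Proposition 3.3 to the images of $g_1,\dots,g_n$, with $\varepsilon=1/n$.
3. Apply Proposition 3.1 to the cyclic subgroup generated by the image of $g_n$.

Let $N_\infty=\bigcup N_n$ and $\Omega=G/N_\infty$. We have $N_\infty\le M_n$ for every $n$. Put $\Omega_n=M_n/N_\infty$.

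**Properties of the group.** The group $\Omega$ is infinite. Otherwise $N_\infty$ would be finitely generated, hence equal to some $N_n$, whereas $G_n$ is infinite. By step 3, $\Omega$ is a torsion group. The measures from step 2 push forward to an asymptotically invariant sequence of probability measures, so $\Omega$ is amenable by Reiter's criterion. In case (B), $\bigcap\Omega_n=1$, so $\Omega$ is residually finite.

**Ideals.** Let $\tau$ be the canonical trace, and let $p_n\in\mathbb C[\Omega]$ be the image of the projection from step 1. For $b\in\mathbb C[\Omega]$, Proposition 5.1(1) gives
$$p_nbp_n=\tau(b)\,p_n\qquad\text{for all large }n. \tag{6.1}$$

A nonzero ideal of $\mathbb C[\Omega]$ contains some $b$ with $\tau(b)=1$. By (6.1) it contains some $p_n$.

Now let $I$ be a nonzero closed ideal of $C^*(\Omega)$. By amenability, $\tau$ is faithful on $C^*(\Omega)$, so $I$ contains a positive element $c$ with $\tau(c)=1$. Choose $b\in\mathbb C[\Omega]$ with $\tau(b)=1$ and $\|c-b\|<1$. By (6.1), $\|p_ncp_n-p_n\|<1$ for large $n$. Thus $p_ncp_n$ is invertible in $p_nC^*(\Omega)p_n$, and $p_n\in I$.

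In both situations, Proposition 5.1(2) shows that the ideal contains $g-1$ for all $g\in\Omega_n$. So it contains the kernel of the map onto $\mathbb C[\Omega/\Omega_n]$.

In case (A), put $\Gamma=\Omega$. This kernel has codimension one, which proves the assertions about ideals. If $1\ne H\trianglelefteq\Gamma$, the kernel of $\mathbb C[\Gamma]\to\mathbb C[\Gamma/H]$ is nonzero, so $H=\Gamma$. Thus $\Gamma$ is simple.

In case (B), put $\Lambda=\Omega$. The assertions about ideals have just been proved. The direct sum of the regular representations of the groups $\Lambda/\Omega_n$ has infinite image on $\Lambda$, so it is faithful on $C^*(\Lambda)$. Thus $C^*(\Lambda)$ is residually finite-dimensional. ∎

### Proof of Corollary 2

We twist by an abelian subgroup, as in [EV]. Take $\Gamma$ from (A). The image of the finite simple group $L$ used in the first application of Proposition 5.1 normally generates $\Gamma$. So $L$ embeds in $\Gamma$, and $\Gamma$ contains a subgroup $F\cong(\mathbb Z/2)^2$.

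Let $J\in\mathbb C[F]\otimes\mathbb C[F]=C(\hat F\times\hat F)$ be the bicharacter $J((a,b),(c,d))=(-1)^{ad}$. It is a unitary 2-cocycle. So $\Delta_J(g)=J(g\otimes g)J^{-1}$ defines a new Hopf \*-algebra structure on the same \*-algebra $\mathbb C[\Gamma]$.

For $g\in F$ we have $\Delta_J(g)=g\otimes g$. For $g\notin F$, both legs of $\Delta_J(g)$ are supported on $FgF$, which does not contain $1$. Hence $\tau$ is still a positive invariant functional, and $(\mathbb C[\Gamma],\Delta_J)$ is the group algebra of a discrete quantum group. It is finitely generated and noncommutative, and its full C\*-algebra is $C^*(\Gamma)$.

If $\Delta_J$ were cocommutative, $J_{21}^{-1}J$ would commute with every $g\otimes g$. This element is the nondegenerate bicharacter $(-1)^{ad+bc}$, so its slices span $\mathbb C[F]$. Then $F$ would be normal in $\Gamma$, contradicting simplicity. ∎
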